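\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\A}{\mathsf a}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Coulomb gases beyond the determinantal case]{Free energy of Coulomb gases on closed manifolds beyond the determinantal case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study one-component Coulomb gases with a smooth background and fixed point charges on a closed Riemannian manifold of dimension $d\ge2$. We prove that the free energy has a complete asymptotic expansion in two regimes: for point particles at fixed high temperature, and at every temperature for particles whose charge is spread over a fixed, sufficiently large number of interparticle distances. Apart from local terms, the expansion consists of a universal multiple of $\log N$ and an explicit constant containing the determinant of the Laplacian. On surfaces, this establishes the predictions of Jancovici--Manificat--Pisani and Zabrodin--Wiegmann for extended charges at every $\beta>0$. For the three-dimensional gas of point particles, it gives the universal term $-\frac16\log N$ and the exact constant term.
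\end{abstract}
\maketitle

\section{Introduction and main results}

In a conducting Coulomb gas the particle correlations have short range, whereas the electric potential fluctuates like a massless free field. Forrester \cite{Fo91} and Jancovici, Manificat and Pisani \cite{JMP94} argued that the free energy should therefore contain that of a free field with the opposite sign. On a surface of Euler characteristic $\chi$, this predicts a term $-\frac{\chi}{12}\log N$ in $\log(Z_N/N!)$, whatever the inverse temperature $\beta$. Zabrodin and Wiegmann \cite{ZW06} went on to predict the constant term; see also \cite{FK14,CLW15}. The same principle was proposed in every dimension in \cite{JT96}, and its consequences were computed in the Debye--H\"uckel approximation in \cite{TT05,Te05}.

The determinantal case $d=\beta=2$ is now well understood. Byun, Kang, Seo and Yang \cite{BKSY25} treated rotationally invariant spherical gases with point charges, compact Riemann surfaces were treated in \cite{KMMW17,SY25,Bo25}, and general planar potentials in \cite{BHWY26}. Without this integrable structure, the known expansions stop at order $N$, with an error that is at best of surface order \cite{LS17,AS21,Se23}. Screening at weak coupling was proved in \cite{BF80,Im83}, and a fluid phase of the planar gas at small $\beta$ was recently established in \cite{BL26}. To our knowledge, the logarithmic and constant terms have not been obtained for $d=2$, $\beta\neq2$, or for any $d\ge3$. In this paper we obtain them, together with all further terms, in the two regimes described below.

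\subsection{Coulomb gases on closed manifolds}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $d\ge2$ and volume one, and let $\rho$ be a smooth positive probability density on $M$. We fix finitely many distinct points $y_l$ carrying charges $q_l\ge0$, and put
\[
n=N+\sum_lq_l .
\]
The microscopic metric $n^{2/d}g$ has volume $n$, so the interparticle distance is of order one. We write $dx$ for its volume element and $\Delta\ge0$ for its Laplacian, and keep $\Delta_g$ for the Laplacian of $g$.

Fix an integer $p\ge d+1$. For $R\ge0$, let $G_R$ be the kernel of $\Delta^{-1}(1+R^2\Delta)^{-p}$, taken to be zero on constants. The partition function at coupling $\gamma>0$ is
\begin{equation}\label{ZN}
Z_N=\int_{M^N}\exp\Big(-\frac\gamma2\iint G_R\,d\sigma\,d\sigma\Big)\prod_{j=1}^Ndx_j,\qquad
\sigma=\sum_{j=1}^N\delta_{x_j}+\sum_lq_l\delta_{y_l}-\rho\,dx .
\end{equation}
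In dimension two, $\gamma=2\pi\beta$.

For $R=0$ this is the usual gas of \emph{point particles}. The self-energy $G_0(x,x)$ is defined as the constant term, as $t\downarrow0$, of the diagonal of $e^{-t\Delta}G_0$. For $d=2,3$ this is the Robin function, up to a universal constant.

For $R>0$ we have a gas of \emph{extended charges}: each charge is spread with the probability kernel $(1+R^2\Delta)^{-p/2}$. The interaction remains Coulombic up to the positive kernel
\begin{equation}\label{Y}
Y_R:=R^2\sum_{j=1}^p(1+R^2\Delta)^{-j}=G_0-G_R+\frac{pR^2}{n},
\end{equation}
which decays exponentially on the scale $R$. Neither $\gamma$ nor $R$ depends on $N$.

\subsection{Main results}

Let $\zeta$ be the spectral zeta function of $\Delta_g$, and put
\[
{\det}'\Delta_g=e^{-\zeta'(0)},\qquad \mathfrak a=\zeta(0)+1 .
\]
Then $\mathfrak a$ is the constant term of the heat trace. It equals $\chi/6$ for $d=2$ and vanishes for odd $d$. A \emph{local invariant of weight $j$} is an $O(d)$-invariant polynomial in the covariant derivatives of the curvature and of $\rho$, with $j$ derivatives in each monomial, the curvature counting for two. Its coefficients may be smooth functions of $\rho$.

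\begin{thm}[\textbf{Free energy expansion on a closed manifold}]\label{main}
Fix $d$, $p$, $0<\rho_-\le1\le\rho_+$ and $q_*\ge0$. There exist $\gamma_0>0$, and $R_0(\gamma)<\infty$ for every $\gamma>0$, with the following property. Suppose that $\rho_-\le\rho\le\rho_+$, that $q_l\le q_*$, and that either
\begin{itemize}
\item[(P)] $R=0$ and $0<\gamma\le\gamma_0$, or
\item[(E)] $\gamma>0$ is arbitrary and $R\ge R_0(\gamma)$.
\end{itemize}
Then for every $J$, as $N\to\infty$,
\begin{align*}
\log\frac{Z_N}{N!}&=\Big(\frac{1-\mathfrak a}{d}-\frac12\Big)\log n+\frac12\log\frac{\gamma\,{\det}'\Delta_g}{2\pi}\\
&\quad+\sum_{j=0}^Jn^{1-\frac{2j}d}\int_M\mathfrak f_j\,d\mathrm{vol}_g+\sum_l\sum_{j=0}^Jn^{-\frac{2j}d}\,\mathfrak g_j(q_l;y_l)+O\big(n^{1-\frac{2J+2}d}\big).
\end{align*}
Here $\mathfrak f_j$ and $\mathfrak g_j(q;\cdot)$ are local invariants of weight $2j$ whose coefficients do not depend on $M$, $g$, $\rho$ or the points $y_l$. The error is uniform for $\rho$ in bounded subsets of $C^\infty(M)$.
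\end{thm}

In odd dimensions the bulk integrals do not contribute at order one, so the constant term is explicit in the absence of point charges.

\begin{cor}[\textbf{The three-dimensional gas}]\label{cor3}
Let $d=3$ and $q_l=0$. In either regime there are functions $f_0,f_1,f_2$ such that
\begin{align*}
\log\frac{Z_N}{N!}&=N\int_Mf_0(\rho)+N^{\frac13}\int_M\big(f_1(\rho)\,\mathrm{Scal}_g+f_2(\rho)|\nabla\rho|^2\big)\\
&\quad-\frac16\log N+\frac12\log\frac{\gamma\,{\det}'\Delta_g}{2\pi}+O(N^{-\frac13}).
\end{align*}
\end{cor}

In dimension two, we may take the background as the area form. For $V\in C^\infty(M)$, let $Z_N[V]$ be \eqref{ZN} with $\rho\equiv1$ and the extra factor $\prod_je^{-V(x_j)}$.

\begin{cor}[\textbf{Surfaces}]\label{cor2}
Let $d=2$ and $\gamma=2\pi\beta$. In either regime, with $\rho_-=\frac12$ and $\rho_+=2$,
\begin{align*}
\log\frac{Z_N[V]}{N!}&=n\Big(f-\int_MV\Big)-\frac\chi{12}\log n+\frac12\log\big(\beta\,{\det}'\Delta_g\big)+\frac1{4\pi\beta}\int_M|\nabla V|^2\\
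&\quad+\sum_l\big(q_lV(y_l)+c(q_l)\big)+c_0\chi+O(n^{-1}),
\end{align*}
where $f$, $c_0$ and the function $c$ depend only on $\beta$, $R$ and $p$.
\end{cor}

We now return to the spherical model of \cite{BKSY25}, without rotational symmetry. Let $\mu=\varrho\,dA$, with $dA=d^2z/\pi$, be a probability measure whose density on the Riemann sphere is smooth and positive. Let $g$ be the conformal metric with area form $\mu$, and write
\[
U(z)=-\int\log|z-w|\,d\mu(w),\qquad I=-\int U\,d\mu,\qquad E=\int\log\varrho\,d\mu .
\]
For $y_l\in\mathbb C$, we define
\[
\mathcal Z_N=\int_{\mathbb C^N}e^{2\pi\beta\,\Sigma_R}\prod_{j<k}|z_j-z_k|^\beta\prod_{j=1}^Ne^{(\beta n-\beta+4)U(z_j)}\prod_l|z_j-y_l|^{\beta q_l}\,dA(z_j).
\]
Here $\Sigma_0=0$. For $R>0$, $\Sigma_R$ is the sum of $qq'\,Y_R$ over all unordered pairs of distinct charges $q,q'$, mobile or fixed.

\begin{cor}[\textbf{The Zabrodin--Wiegmann formula on the sphere}]\label{corS}
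Put $V=(1-\frac\beta4)(\log\varrho-4U)$. In either regime of Corollary~\ref{cor2},
\begin{align*}
\log\frac{\mathcal Z_N}{N!}&=-\frac\beta2In^2-\Big(1-\frac\beta4\Big)N\log n+\Big(\tilde f-\Big(1-\frac\beta4\Big)(E+4I)-\beta\sum_lq_lU(y_l)\Big)n\\
&\quad+\Big(\frac\beta4\sum_lq_l^2-\frac16\Big)\log n+\frac12\log{\det}'\Delta_g+\frac1{4\pi\beta}\int_{\mathbb C}|\nabla V|^2\,d^2z+\tilde c_0\\
&\quad+\sum_l\Big(q_lV(y_l)+\frac{\beta q_l^2}4\log\varrho(y_l)+\tilde c(q_l)\Big)-\beta\sum_{l<l'}q_lq_{l'}\log|y_l-y_{l'}|+O(n^{-1}),
\end{align*}
where $\tilde f$, $\tilde c_0$ and $\tilde c$ depend only on $\beta$, $R$ and $p$.
\end{cor}

\begin{rem}
By Polyakov's formula, the determinant and the Dirichlet integral combine into a Liouville action with coefficient proportional to $1-\frac{3(4-\beta)^2}{2\beta}$. This is the gravitational anomaly found in \cite{ZW06,FK14,CLW15}. It does not depend on $R$. If we set $\beta=2$, take $\mu$ radial and put one charge at the origin, the logarithmic and the $\mu$-dependent terms agree with \cite[Theorem 1.1]{BKSY25}.
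\end{rem}

\begin{ex}
On a flat torus with $\rho\equiv1$ and no point charges, all local terms but the first vanish. Hence
\[
\log\frac{Z_N}{N!}=Nf+\Big(\frac1d-\frac12\Big)\log N+\frac12\log\frac{\gamma\,{\det}'\Delta_g}{2\pi}+O(N^{-\infty}).
\]
This is the sign-reversed Casimir term of \cite{Fo91,JT96} for periodic jellium.
\end{ex}

\begin{rem}
We do not prove the conjecture for point particles at large $\beta$, where the gas is expected to crystallise. Regime (E) shows that the predicted formula is correct at every temperature once the interaction is softened at a fixed microscopic distance. We give no numerical values for $\gamma_0$ or $R_0$, and we do not treat boundaries.
\end{rem}

\begin{rem}
The combination of a Mayer series, the sine-Gordon transformation and an expansion around the wells of the resulting action is due to Brydges and Federbush \cite{BF80}, and was adapted to jellium by Imbrie \cite{Im83}. Its Gaussian approximation is the computation of \cite{TT05,Te05}. Two further points are needed here. First, at fixed $\beta$ the gradient term of the action is too weak to separate the wells, so we label wells by polynomials. Second, the expansion uses a decomposition into cells, whereas the theorem asserts that the non-Gaussian correction is an integral of geometric invariants. We obtain this by a deformation to the Gaussian model whose derivative can be localised intrinsically.
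\end{rem}

\subsection*{Plan of the paper}
Section~\ref{S2} rewrites $Z_N$ as a functional integral and states the main estimate, Proposition~\ref{key}. Section~\ref{S3} proves this estimate. In Section~\ref{S4} we derive the theorem and its corollaries.

\section{Preliminaries and outline of the proof}\label{S2}

Throughout, $m=p+1$. Constants $c$ and $C$ are called \emph{absolute} if they depend only on $d$, $p$ and $\rho_\pm$.

\subsection{The short-range part}

In case (E), put $S=R$ and $w=0$. In case (P), define $S$ by $\gamma S^2=\delta^2$, where $\delta$ is a small constant chosen in Lemma~\ref{adm}, and put $w=\gamma Y_S$, with the finite part on the diagonal. Since $\sigma$ is neutral, we may in both cases replace $\gamma G_R$ by $\gamma G_S+w$ in \eqref{ZN}.

We use the following standard consequences of the heat kernel parametrix and Gaussian bounds \cite{BGV,LY86}. They hold once the metric is sufficiently flat on the scale $S$. Let $t=\dist(x,y)/S$, and let $\Phi(t)$ be $1+t^{2-d}$ for $d\ge3$ and $\log(2+1/t)$ for $d=2$. In case (P),
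\begin{equation}\label{wbound}
0\le w(x,y)\le C\delta^2S^{-d}\Phi(t)e^{-t/2},\qquad w(x,y)\ge c\,\delta^2S^{-d}\Phi(t)\quad(t\le1).
\end{equation}
If the metric depends smoothly on parameters, the derivatives of $w$ in these parameters obey the upper bound with other constants, and $w(x,x)$ is smooth in $x$ and in the parameters. If two metrics agree on a ball of radius $r$, the two kernels differ by a smooth function that is $O(e^{-cr})$, with its derivatives, on the concentric ball of radius $r/2$.

Let $z$ be a complex function with $|z|\le2\rho_+$. For small $\delta$, the Mayer series \cite{BK87} converges:
\[
\log\sum_{j\ge0}\frac1{j!}\int e^{-\sum_{i<i'}w(x_i,x_{i'})}\prod_iz(x_i)\,dx_i=\int\hat\nu_z(d\omega).
\]
Here $\hat\nu_z$ is the measure on configurations $\omega=\sum_{i\le j}\delta_{x_i}$, $j\ge1$, given by
\begin{equation}\label{tree}
\frac1{j!}\sum_T\prod_{ii'\in T}\big(-w(x_i,x_{i'})\big)\int e^{-\sum_{i<i'}s_{ii'}w(x_i,x_{i'})}\,dp_T(s)\prod_iz(x_i)\,dx_i .
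\end{equation}
The sum is over trees on $j$ vertices, and $p_T$ is a probability measure on matrices with entries in $[0,1]$.

On $\R^d$, a constant activity $z$ gives the density $\int\omega\,\hat\nu_z(d\omega)=z+O(\delta^2)$, which is analytic in $z$. Let $z(\rho)$ be the inverse function. In case (E), $z(\rho)=\rho$.

\subsection{The sine-Gordon transformation}

Consider data $(\Lambda,A,\nu,b)$ of the following kind. Here $\Lambda>0$, and $A$ is a nonnegative elliptic quadratic form on $H^m(M)$ whose kernel consists of the constants. Further, $\nu$ is a real measure on finite signed configurations $\omega=\sum_i\pm\delta_{u_i}$, and $b$ is a real measure on $M$.

Let $\mathfrak m$ be the product of Lebesgue measure for the mean of $\varphi$ and the Gaussian measure of covariance $(\Lambda A)^{-1}$ for $\varphi$ modulo constants. Put
\[
H(\varphi)=\int\langle\omega,\varphi\rangle^2\,\nu(d\omega),\qquad\mathcal N=\int e^{-\Lambda H(\varphi)/2}\,d\mathfrak m .
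\]
If $\Lambda b(M)\in\Z$, we define
\begin{equation}\label{Xi}
\Xi=\frac1{\mathcal N}\int_{\varphi\bmod2\pi}\exp\Big(-i\Lambda\int\varphi\,db-\Lambda\int\big(1-e^{i\langle\omega,\varphi\rangle}\big)\nu(d\omega)\Big)\,d\mathfrak m .
\end{equation}
This number depends only on $\Lambda A$, $\Lambda\nu$ and $\Lambda b$.

For the gas, we write $\sigma_0=\sum_lq_l\delta_{y_l}-\rho\,dx$ and
\begin{gather*}
v(x)=\log z(\rho(x))+\tfrac12w(x,x)-(w\rho)(x),\qquad\tau=\gamma^{-1}\Delta(1+S^2\Delta)^pv,\\
z_*(x)=z(\rho(x))\prod_le^{-q_lw(x,y_l)} .
\end{gather*}
Given a length $\ell$, we choose
\begin{equation}\label{data}
\Lambda=\ell^d,\quad\Lambda A(\varphi)=\gamma^{-1}\langle\varphi,\Delta(1+S^2\Delta)^p\varphi\rangle,\quad\Lambda\nu=\hat\nu_{z_*},\quad\Lambda b=-\sigma_0-\tau\,dx .
\end{equation}
Note that $\Lambda b(M)=N$.

\begin{lem}\label{SG}
With the data \eqref{data}, we have $Z_N/N!=e^{\mathcal R}\,\mathcal N\,\Xi/(2\pi)$, where
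\[
\mathcal R=-\tfrac12\langle\sigma_0,w\sigma_0\rangle+\langle v,\sigma_0\rangle+\tfrac12\langle v,\tau\rangle+\int\hat\nu_{z_*}(d\omega).
\]
\end{lem}

\begin{proof}
We expand $\langle\sigma,w\sigma\rangle$ and use $\sum_jv(x_j)=\langle v,\sigma-\sigma_0\rangle$. The integrand of \eqref{ZN} becomes
\[
e^{-\frac12\langle\sigma_0,w\sigma_0\rangle+\langle v,\sigma_0\rangle}\;e^{-\frac\gamma2\langle\sigma,G_S\sigma\rangle-\langle v,\sigma\rangle}\;e^{-\sum_{i<j}w(x_i,x_j)}\prod_jz_*(x_j).
\]
After completing the square, the middle factor equals $e^{\langle v,\tau\rangle/2}$ times
\[
\frac1{2\pi}\int_{\varphi\bmod2\pi}e^{i\sum_j\varphi(x_j)-i\Lambda\int\varphi\,db}\,d\mathfrak m .
\]
This integral vanishes if the number of particles differs from $N$. We may therefore sum over that number and apply the Mayer series with activity $z_*e^{i\varphi}$.
\end{proof}

From now on, lengths are measured in the unit $\ell$.

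\subsection{The main estimate}

Put $r_0=4d$. An \emph{$r$-flat frame} on a closed manifold consists of the following.
\begin{itemize}
\item A reference metric of injectivity radius at least $r$. In normal coordinates on balls of radius $r$ it is within $\frac1{10}$ of the Euclidean metric, and its curvature and first $4m$ curvature derivatives are at most $1/r$.
\item A $1$-separated, $d$-dense set $\Gamma$, with normal coordinates on each ball $B_x=B(x,r_0)$, $x\in\Gamma$.
\item A partition of unity $(\theta_x)_{x\in\Gamma}$ with $\operatorname{supp}\theta_x\subset B(x,r_0/2)$, $\theta_x\ge c$ on $B(x,1)$, and derivatives up to order $2m$ bounded by $C$.
\end{itemize}
Two points of $\Gamma$ are \emph{adjacent} if their distance is less than $4r_0$.

For a configuration $\omega$ of $|\omega|$ points $u_i$, let $\mathcal L(\omega)$ be the length of a minimal geodesic spanning tree. Let $Y(\omega)$ be the set of points of $\Gamma$ within distance $d$ of this tree. This set is connected, its balls cover $\omega$, and $|Y(\omega)|\le C(1+\mathcal L(\omega))$.

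In the next definition, $C_0$ is an absolute constant. The absolute constants $L$ (large) and $\kappa$ (small) are fixed in Section~\ref{S3}.

\begin{defi}[\textbf{Admissible data}]
The data $(\Lambda,A,\nu,b)$ are \emph{$K$-admissible} if the following hold.
\begin{itemize}
\item[(A1)] $A(\varphi,\psi)=\sum_{1\le i,j\le m}\int\langle a_{ij}\nabla^i\varphi,\nabla^j\psi\rangle$ with $\|a_{ij}\|_{C^m}\le K$, and
\[
\sum_{x\in\Gamma}\|\partial^m\varphi\|^2_{L^2(B_x)}\le\kappa A(\varphi),\qquad\|\nabla\varphi\|_{L^2}^2\le K\Lambda A(\varphi).
\]
\item[(A2)] $\nu=\nu^0+\nu^1$. The measure $\nu^0$ is carried by single charges $\pm\delta_u$, with two densities bounded by $C_0$. Their sum $f$ satisfies $f\ge0$ and $\int\theta_xf\ge1/C_0$ for all $x$. For all functions $\phi\ge0$,
\[
\int e^{L(|\omega|+\mathcal L(\omega))}\sum_i\phi(u_i)\,|\nu^1|(d\omega)\le\kappa\int\phi .
\]
\item[(A3)] The measure $b'=b-\int\omega\,\nu(d\omega)$ satisfies $\Lambda|b'|(B_x)\le K$ for all $x$.
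\end{itemize}
\end{defi}

A \emph{smooth family} consists of admissible data, with fixed frame and fixed $\Lambda$, such that all derivatives of $a_{ij}$, $\nu^0$, $\nu^1$ and $\Lambda b'$ in the parameters are bounded in the norms above. A derivative is \emph{concentrated at $y$} if it vanishes away from a ball of bounded radius around $y$. For $\nu$, this means that it vanishes on configurations that miss the ball.

\begin{prop}\label{key}
For every $K$ there is $\Lambda_0$ such that the following holds for $\Lambda\ge\Lambda_0$ and large $r$. To each $r$-flat frame and $K$-admissible data one can assign a number $\Psi$ with these properties.
\begin{itemize}
\item[(a)] $\Psi=O(\Lambda^{-1/3}|\Gamma|)$, and the same bound holds for each derivative of $\Psi$ in a smooth family.
\item[(b)] If $\Lambda b(M)\in\Z$ and $|\Gamma|\le r^{3d}$, then $\log|\Xi|=\re\Psi+O(\Lambda^{-1/3}e^{-cr})$. The same holds for first derivatives in smooth families with $b$ fixed.
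\item[(c)] Let two frames coincide on $B(y,r')$, where $r'\le r$. Consider a smooth one-parameter family on each, with $b$ fixed and derivative concentrated at $y$. Suppose that on this ball the forms $A$ coincide, and that $\nu$, $b$, $\Lambda b'$ and their first derivatives differ by $O(e^{-c'r'})$. Then the two derivatives $\dot\Psi$ differ by $O(\Lambda^{-1/3}e^{-cr'})$.
\end{itemize}
Here $c$ and the implied constants depend only on $K$, $c'$ and the bounds for the families.
\end{prop}

We check that the proposition applies to the gas. Call a metric and a density \emph{slowly varying} on an $r$-flat frame if the metric differs from the reference metric by $o(1)$, and the derivatives of $\rho$ are $o(1)$, in every $C^j$ norm as $r\to\infty$. Point charges are assumed to be at least $r$ apart.

\begin{lem}\label{adm}
One can choose $\delta$, $\ell$, $K$, and then $\gamma_0$ or $R_0(\gamma)$, so that $\Lambda\ge\Lambda_0(K)$ and the data \eqref{data} are $K$-admissible, with a fixed margin, for slowly varying metrics and densities and all large $r$. If the metric and the density depend on parameters with bounded derivatives, the data form a smooth family.
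\end{lem}

\begin{proof}
In case (P) take $\ell=4LS$. In case (E) define $\ell$ by $\gamma\ell^{2m}=\delta^2R^{2p}$. With $\Delta$ now the Laplacian in the unit $\ell$, the operator of $A$ is
\[
\delta^{-2}(4L)^{-2m}\Delta(16L^2+\Delta)^p\quad\text{in case (P)},\qquad\delta^{-2}\Delta(\ell^2R^{-2}+\Delta)^p\quad\text{in case (E)}.
\]
For fixed $\delta$, we have $\Lambda\to\infty$ as $\gamma\to0$ in case (P). In case (E), $\Lambda\to\infty$ and $\ell/R\to0$ as $R\to\infty$.

Commuting derivatives and interpolating gives
\[
\sum_x\|\partial^m\varphi\|^2_{L^2(B_x)}\le C\langle\varphi,\Delta^m\varphi\rangle+o(1)\|\nabla\varphi\|^2 .
\]
Also $\Lambda A(\varphi)\ge\gamma^{-1}\ell^{d-2}\|\nabla\varphi\|^2$. Hence (A1) holds for small $\delta$, with $K$ independent of $\gamma\le1$ in case (P) and independent of $R$ in case (E).

Let $\nu^0$ be the one-particle term, so that $f=z_*$. A point charge changes $f$ by $O(q_*/\Lambda)$ in $L^1$, because $1-e^{-qw}\le qw$. So the bounds on $f$ hold.

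By \eqref{wbound}, $\int w(x,y)e^{L\dist(x,y)}dy\le C\delta^2$. By \eqref{tree} and Cayley's formula, the norm of $\nu^1$ in (A2) is at most
\[
\sum_{j\ge2}\frac{j^{j-1}}{j!}(2\rho_+e^L)^j(C\delta^2)^{j-1},
\]
which is less than $\kappa/2$ for small $\delta$.

Without point charges, the choice of $z(\rho)$ gives $b'=o(1)$ as $r\to\infty$, since the local geometry tends to the flat one with constant density. By the same tree bound, a point charge adds $O(q_*)$ to the total variation of $\Lambda b'$. This gives (A3).

Finally, \eqref{wbound} shows that each derivative of $w$ in the parameters is $O(1+w)$. Thus the derivatives of $e^{-sw}$ are bounded uniformly in $s\in[0,1]$, and those of $z_*$ are bounded too. Differentiating \eqref{tree} a fixed number of times therefore costs only a power of $j$.
\end{proof}

The proof of Theorem~\ref{main} now runs as follows. The factor $\mathcal N$ is Gaussian and produces the universal terms. The term $\mathcal R$ is visibly local. We deform the data until $\Xi=1$, and use Proposition~\ref{key} to show that the derivative of $\log|\Xi|$ along the deformation is local as well.

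\section{Cluster expansion around the wells}\label{S3}

In this section we prove Proposition~\ref{key}. The letters $c,C$ denote absolute constants. The letter $K$ also denotes any constant depending on the admissibility constant.

\subsection{Labels and coercivity}

Let $\Pi_x$ be the orthogonal projection of $L^2(B_x)$ onto the polynomials of degree less than $m$. A \emph{label} at $x$ is such a polynomial $P_x$ with integer coefficients. For a function $\varphi$, let $t_{x,\alpha}$ be the coefficients of $\Pi_x\varphi-2\pi P_x$, and put
\[
e_x=\|\varphi-2\pi P_x\|^2_{L^2(B_x)},\quad D_x=\|\varphi-\Pi_x\varphi\|^2_{L^2(B_x)},\quad\pi_x=\tfrac12\sum_\alpha(|t_{x,\alpha}|-\pi)_+^2 .
\]
Let $\iota_x=1$ if $P_x$ is not constant, and $\iota_x=0$ otherwise.

\begin{lem}\label{local}
There is an absolute constant $c_1>0$ such that
\[
\int\theta_xf\,(1-\cos\varphi)+\pi_x+D_x\ge c_1(e_x+\iota_x).
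\]
\end{lem}

\begin{proof}
Let $Q=\Pi_x\varphi$. Since $1-\cos Q\le2(1-\cos\varphi)+(\varphi-Q)^2$, it suffices to treat $\varphi=Q$. We have $\theta_xf\ge c$ on a set $F\subset B_x$ of measure at least $c$. Let $\Delta_Q$ be the distance in $L^2(B_x)$ from $Q$ to the constants $2\pi\Z$. We claim that
\begin{equation}\label{poly}
\int_F(1-\cos Q)\ge c\min(1,\Delta_Q^2).
\end{equation}

Suppose this fails along a sequence $(Q_j,F_j)$. If the nonconstant coefficients of $Q_j$ tend to infinity, then $\int_{B_x}e^{ikQ_j}\to0$ for every integer $k\ne0$ by van der Corput's lemma \cite[Ch.~VIII]{St93}. Then $Q_j$ equidistributes modulo $2\pi$, which is impossible.

So a subsequence converges modulo $2\pi\Z$. The limit takes values in $2\pi\Z$ on a set of positive measure, and is therefore constant. Hence $\Delta_{Q_j}\to0$. In this situation \eqref{poly} follows from $\int_F\tilde Q^2\ge c\|\tilde Q\|^2$ for polynomials $\tilde Q$ of degree less than $m$. This last bound holds by compactness, because nonzero polynomials vanish only on null sets. The claim is proved.

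If $\Delta_Q$ is not small, the lemma follows from \eqref{poly} and $e_x\le C(1+\pi_x)$. If $\Delta_Q$ is small and $2\pi P_x$ is the nearest constant, it follows from \eqref{poly}. If $\Delta_Q$ is small and $2\pi P_x$ is not the nearest constant, some $|t_{x,\alpha}|$ exceeds $3\pi/2$, and $\pi_x\ge c(1+e_x)$.
\end{proof}

Applying the lemma to small multiples of a smooth function $\psi$, with $P_x=0$, gives
\begin{equation}\label{quad}
\tfrac12\int\theta_xf\psi^2+\|\psi-\Pi_x\psi\|^2_{L^2(B_x)}\ge c_1\|\psi\|^2_{L^2(B_x)} .
\end{equation}
The Poincar\'e and interpolation inequalities give
\begin{equation}\label{poinc}
D_x\le C\|\partial^m\varphi\|^2_{L^2(B_x)},\qquad\|\varphi-2\pi P_x\|^2_{H^m(B_x)}\le C\big(e_x+\|\partial^m\varphi\|^2_{L^2(B_x)}\big).
\end{equation}
By (A2), $|H(\psi)-\int f\psi^2|\le\kappa\|\psi\|^2_{L^2}$. Hence, for small $\kappa$,
\begin{equation}\label{coer}
(A+H)(\psi)\ge c\|\psi\|^2_{H^m}.
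\end{equation}

Let $\xi$ be the Gaussian field with covariance $\mathcal C=(A+H)^{-1}$. Put $k=\lfloor d/2\rfloor+1$, and let $\|\cdot\|_x$ be the norm of $H^k(B_x)$. It dominates the supremum norm on $B_x$.

\begin{lem}\label{cov}
We have $\E\|\xi\|_x^2\le C$. For some $\mu=\mu(K)>0$ we can write $\theta_x\mathcal C\theta_y=\sum_j\lambda_j\,\phi_j\otimes\phi_j'$, where $\phi_j,\phi'_j$ are unit vectors of $H^k$ supported in $B_x,B_y$, and
\[
\sum_j|\lambda_j|\le Ke^{-\mu\dist(x,y)}.
\]
In a smooth family the derivatives of $\mathcal C$ obey the same bound, with other constants in place of $K$. A derivative concentrated at a point has additional exponential decay away from that point. In the situation of Proposition~\ref{key}(c), the two covariances and their first derivatives differ on $B(y,r'/2)$ by a factor $O(e^{-c_Kr'})$ times a bound of this form.
\end{lem}

\begin{proof}
Conjugate $A+H$ by $e^{2\mu\varsigma}$, where $\varsigma$ is a smoothed distance function. By (A1) and (A2), this changes the form by at most $K\mu\|\psi\|^2_{H^m}$. For small $\mu$, \eqref{coer} then bounds $\theta_x\mathcal C\theta_y:H^{-m}\to H^m$ by $Ke^{-2\mu\dist(x,y)}$.

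Since $m-k>d/2$, the embedding $H^m(B_x)\subset H^k(B_x)$ is Hilbert--Schmidt. This gives the trace norm bound, and together with \eqref{coer} it gives the first assertion.

For derivatives, use $\dot{\mathcal C}=-\mathcal C(\dot A+\dot H)\mathcal C$. For the comparison, use
\[
\varsigma\,\mathcal C_1-\mathcal C_2\,\varsigma=\mathcal C_2\big((A_2+H_2)\varsigma-\varsigma(A_1+H_1)\big)\mathcal C_1,
\]
where now $\varsigma$ is a cutoff supported in $B(y,r')$ and equal to one on $B(y,3r'/4)$.
\end{proof}

\subsection{Atoms}

Let $\Theta(t)$ be the probability that $|t+\Lambda^{-1/2}\mathsf Z|\le\pi$, where $\mathsf Z$ is a standard normal variable. This function is entire, and
\[
\sum_{j\in\Z}\Theta(t-2\pi j)=1,\qquad\Theta(t)\le e^{-\Lambda(|t|-\pi)_+^2/2},\qquad|\Theta(t+is)|\le e^{\Lambda s^2/2}\Theta(t).
\]
The last inequality also holds for $1-\Theta$. Put $\Theta_x=\prod_\alpha\Theta(t_{x,\alpha})$ and $h=\sum_x\theta_xP_x$.

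We insert $1=\sum_{(P_x)}\prod_x\Theta_x$ into \eqref{Xi}. We may then integrate over all $\varphi$ and sum over the labels modulo a common integer. Substitute
\[
\varphi=\psi+2\pi h,\qquad\psi=\Lambda^{-1/2}\xi .
\]
The Cameron--Martin formula gives
\begin{equation}\label{wells}
\Xi=\sum_{(P_x)\bmod\Z}e^{-2\pi i\Lambda\int h\,db}\;\E\Big[e^{-\Lambda A(\psi,2\pi h)-\frac\Lambda2A(2\pi h)}\prod_x\Phi_x\prod_Ye^{-\Lambda W_Y}\Big].
\end{equation}
Here $\Phi_x=\Theta_xe^{-\Lambda W_x}$. With $\mathcal W(\omega)=1-e^{i\langle\omega,\varphi\rangle}+i\langle\omega,\psi\rangle-\frac12\langle\omega,\psi\rangle^2$, we have set
\[
W_x=\int\theta_x\,\mathcal W\,d\nu^0+i\int\theta_x\psi\,db',\qquad W_Y=\int_{Y(\omega)=Y}\mathcal W\,d\nu^1 .
\]

The \emph{increments} at $x$ are the polynomials $P_y-P_x(x)$ for $\dist(x,y)<3r_0/2$, including $y=x$. Let $|h|_x$ be the Euclidean norm of their coefficients. They determine $h$ on $B_x$ up to an integer. We call $x$ \emph{good} if $|h|_x=0$, and \emph{bad} otherwise. On the ball of a good point, $h$ is a constant integer.

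In \eqref{wells}, write $\Phi_x=1+(\Phi_x-1)$ for good $x$ and $e^{-\Lambda W_Y}=1+(e^{-\Lambda W_Y}-1)$ for every $Y$, and multiply out. In a given term, a point is \emph{active} if it is bad, if its factor $\Phi_x-1$ was chosen, or if it belongs to a chosen set $Y$.

An \emph{atom} $\A$ is a connected component $X$ of an active set, together with the increments at its points. Let $u_\A$ equal $e^{2\pi ih}$ on $\bigcup_{x\in X}B_x$ and one elsewhere. This function is smooth, since the boundary of the union lies in balls of good points. Atoms are \emph{separated} if no point of one equals or is adjacent to a point of another.

A family of separated atoms comes from a configuration of labels exactly when $\prod u_\A$ has a continuous logarithm $2\pi ih$. In that case the labels are recovered by choosing, at each $x$, the integer $P_x(x)$ for which the increments at $x$ reproduce $h$ on $B_x$. The condition says that $\sum[u_\A]=0$ in $H^1(M;\Z)$. We impose it by inserting $\prod\vartheta([u_\A])$ and averaging over the characters $\vartheta$ of this group.

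Call an atom \emph{small} if its diameter is less than $r/2$. Then $u_\A=1$ outside a coordinate ball. As $d\ge2$, we have $u_\A=e^{2\pi ih_\A}$ for a unique $h_\A$ supported in that ball. The phase of the atom is $\exp(-2\pi i\Lambda\int h_\A\,db)$.

For other atoms, we define $h_\A$ by continuing $(2\pi i)^{-1}\log u_\A$ along fixed paths from a base point. If $\Lambda b(M)\in\Z$, the resulting phase is well defined, and the phases of an admissible family multiply to the phase in \eqref{wells}.

The weight $w_\A(\xi)$ of an atom is the product of its phase, of $\vartheta([u_\A])$, and of
\[
e^{-\Lambda A(\psi,2\pi h_\A)-\frac\Lambda2A(2\pi h_\A)}\prod_{x\in X\text{ bad}}\Phi_x\;\sum_{I,\mathcal Y}\prod_{x\in I}(\Phi_x-1)\prod_{Y\in\mathcal Y}(e^{-\Lambda W_Y}-1).
\]
The sum is over sets $I$ of good points and families $\mathcal Y$ whose union with the bad points is $X$. The form $A$ involves only the smooth differential $dh_\A=du_\A/(2\pi iu_\A)$. The weight depends only on $\xi$ in $\bigcup_{x\in X}B_x$, and
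\begin{equation}\label{atoms}
\Xi=\int d\vartheta\sum_{\text{separated families}}\E\prod_\A w_\A .
\end{equation}

\subsection{Estimates for atoms}

Put
\begin{align*}
Q_x&=\tfrac12\int\theta_xf\psi^2+D_x-c_1(e_x+\iota_x),\\
\mathcal G_\A(\xi)&=-\Lambda A(\psi,2\pi h_\A)-\tfrac\Lambda2A(2\pi h_\A)+\sum_{x\in X}\big(\Lambda Q_x+c_2\|\xi\|_x^2\big),\\
\mathcal E_\A&=c_2\sum_{x\in X\text{ bad}}\big(\Lambda+K^{-1}|h|_x^2\big),
\end{align*}
where $c_2$ is a small absolute constant. By \eqref{quad}, $\mathcal G_\A$ is a convex quadratic polynomial in $\xi$, and $Q_x\ge0$ at good points.

Given separated atoms and a partition of them into blocks, we may give each block its own independent copy of $\xi$. We write $\E_s$ for any centred Gaussian law whose covariance is a convex combination of the covariances obtained in this way.

\begin{lem}\label{gauss}
For separated atoms with supports $X_\A$,
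\[
\E_s\exp\sum_\A\mathcal G_\A\le\prod_\A e^{C|X_\A|-\mathcal E_\A}.
\]
\end{lem}

\begin{proof}
Consider one block and $\xi\in H^m(M)$. Define $\varphi$ locally, using the increments of this block and zero increments elsewhere. We apply \eqref{quad} at the points outside the block and obtain
\[
\sum_\A\mathcal G_\A-\tfrac12(A+H)(\xi)\le\Lambda\Big(-\tfrac12A(\varphi)+\sum_{x\in\Gamma}\big(D_x-c_1e_x-c_1\iota_x\big)\Big)+C(\kappa+c_2)\|\xi\|^2_{H^m}.
\]
By (A1) and \eqref{poinc}, the first term on the right is at most
\[
-\tfrac\Lambda4A(\varphi)-c\Lambda\sum_x\big(\|\varphi-2\pi P_x\|^2_{H^m(B_x)}+\iota_x\big).
\]
The last sum controls three quantities.
\begin{itemize}
\item It controls $\|\psi\|^2_{H^m}$, because $\psi=\sum_x\theta_x(\varphi-2\pi P_x)$.
\item It controls the number of bad points. Indeed, a bad point $x$ has a neighbour $y$ with $\iota_y=1$ or $\iota_x=1$, or else with a different constant label, in which case $e_x+e_y\ge c$.
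\item Together with $\|\nabla\varphi\|^2\le K\Lambda A(\varphi)$, it controls $\sum_x|h|_x^2$.
\end{itemize}
Hence, for small $\kappa$ and $c_2$,
\begin{equation}\label{sup}
\sum_\A\mathcal G_\A(\xi)\le\tfrac12(A+H)(\xi)-c\|\xi\|^2_{H^m}-\sum_\A\mathcal E_\A .
\end{equation}

Let $\frac12\mathcal B$ be the quadratic part of $\sum\mathcal G_\A$. Then $0\le\mathcal B(\xi)\le C\sum_{x\in\bigcup X_\A}\|\xi\|_x^2$, and \eqref{sup} gives $\mathcal B\le(1-c)(A+H)$. Summing over blocks, we find for every partition that
\[
\sum\mathcal G_\A\le\tfrac12\|\cdot\|^2-\sum\mathcal E_\A,\qquad\mathcal B\le(1-c)\|\cdot\|^2,
\]
where $\|\cdot\|$ is the Cameron--Martin norm.

For a convex combination with weights $\lambda_j$, the squared Cameron--Martin norm of $\xi$ is the infimum of $\sum\lambda_j\|\xi_j\|_j^2$ over $\xi=\sum\lambda_j\xi_j$. Both inequalities therefore persist, by convexity. The Gaussian integral equals
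\[
\det(1-\mathcal B)^{-1/2}\exp\sup\Big(\sum\mathcal G_\A-\tfrac12\|\cdot\|^2\Big).
\]
Finally, $\tr\mathcal B\le C\sum|X_\A|$ by Lemma~\ref{cov}.
\end{proof}

\begin{lem}\label{point}
Let $L_0$ be given. For $L$ large in terms of $L_0$, for $\eta=\eta(K)$ small and for $\Lambda$ large, the following holds. If $\xi$ is real and $\xi'$ is complex with $\|\xi'\|_x\le C\eta$ for all $x$, then
\[
|w_\A(\xi+\xi')|\le\Lambda^{-1/3}(Ce^{-L_0})^{|X|}\exp\Big(\mathcal G_\A(\xi)-\frac{c_2}2\sum_{x\in X}\|\xi\|_x^2+\frac14\mathcal E_\A\Big).
\]
The constant $C$ does not depend on $L_0$. The bound remains true, with the same $\mathcal G_\A$, if $\nu$ and $\Lambda b'$ receive sufficiently small complex perturbations in $W_x$ and $W_Y$.
\end{lem}

\begin{proof}
For real fields,
\[
|\Theta_x|\le e^{-\Lambda\pi_x},\qquad\re W_x=\int\theta_xf(1-\cos\varphi)-\tfrac12\int\theta_xf\psi^2 .
\]
So Lemma~\ref{local} gives $|\Phi_x|\le e^{\Lambda Q_x}$.

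On $B_x$, the function $Ah_\A$ is bounded by $K|h|_x$. Hence the shift $\xi'$ multiplies the bound for $\Phi_x$, and the modulus of the factor containing $A$, by at most
\[
C\exp\big(C\eta\|\xi\|_x^2+C\eta\Lambda\mathbf 1_{x\text{ bad}}+K\eta\sqrt\Lambda\,|h|_x\big)
\]
for each $x$. For small $\eta$, the last two terms sum to less than $\mathcal E_\A/16$.

At a good point $\mathcal W$ is of third order in $\psi$. By (A3),
\[
\Lambda|W_x|+|\Theta_x-1|\le K\Lambda^{-1/2}(1+\|\xi\|_x)^3 .
\]
Using $|e^{-z}-1|\le|z|\max(1,|e^{-z}|)$ and $Q_x\ge0$, we obtain for large $\Lambda$
\begin{equation}\label{good}
e^{L_0}|\Phi_x-1|\le\Lambda^{-1/3}\exp\big(\Lambda Q_x+\tfrac{c_2}8\|\xi\|_x^2\big).
\end{equation}

Next put $T=\Lambda\sum_{Y\subset X}e^{L_0|Y|}|W_Y|$. The sum of $\prod_{Y\in\mathcal Y}e^{L_0|Y|}|e^{-\Lambda W_Y}-1|$ over all families $\mathcal Y$ is at most $e^T$.

Let $t=\langle\omega,\psi\rangle$, evaluated at the shifted field. If $\omega$ avoids the balls of bad points, then $|\mathcal W|\le Ce^{|\omega|}\min(|t|^2,|t|^3)$. In general, $|\mathcal W|\le Ce^{|\omega|}(1+|t|^2)$. For $L\ge CL_0+C$, condition (A2) therefore gives
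\[
T\le C\kappa\sum_{x\in X}\big(1+\|\xi\|_x^2+\Lambda\mathbf 1_{x\text{ bad}}\big).
\]
If $X$ has no bad point, it also gives $T\le C\Lambda^{-1/2}\sum_{x\in X}(1+\|\xi\|_x)^3$.

Every good point of $X$ lies in $I$ or in a member of $\mathcal Y$, so we may extract a factor $e^{-L_0}$ for each of them. If $X$ has no bad point, $I$ and $\mathcal Y$ are not both empty. Apart from the exponentials in \eqref{good}, their sum is then at most
\[
(1+\Lambda^{-1/3})^{|X|}e^T-1\le\big(|X|\Lambda^{-1/3}+T\big)2^{|X|}e^T,
\]
and the claim follows for small $\kappa$. If $X$ has bad points, the missing factors $\Lambda^{-1/3}$ and $e^{-L_0}$ are supplied by $e^{-\mathcal E_\A/16}$.

A complex perturbation of $\nu$ or $\Lambda b'$ of norm at most $\min(\eta,\kappa)$ adds only terms of the types already estimated.
\end{proof}

\subsection{Proof of Proposition~\ref{key}}

\emph{Decoupling.} We apply the Brydges--Kennedy--Abdesselam--Rivasseau formula \cite{BK87,AR95} to each term of \eqref{atoms}:
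\[
\E\prod_\A w_\A=\sum_{F}\int_{[0,1]^F}\E_s\Big[\prod_{\A\A'\in F}\mathcal D_{\A\A'}\prod_\A w_\A\Big]ds .
\]
The sum is over forests on the atoms. The operator $\mathcal D_{\A\A'}$ differentiates $w_\A$ and $w_{\A'}$ once each and contracts the derivatives with $\mathcal C$. Under $\E_s$, the covariance between two atoms is multiplied by the minimum of $s$ along the path joining them, and by zero if there is no such path. This is a convex combination of the kind allowed in Lemma~\ref{gauss}.

The expression factorises over the trees of $F$. Call a nonempty family $\mathcal P$ of separated atoms a \emph{polymer}, and let $\mathfrak z(\mathcal P)$ be the sum of the terms in which $F$ is a spanning tree of $\mathcal P$. The integrand in \eqref{atoms} is then the partition function of mutually separated polymers with weights $\mathfrak z$.

\emph{Bounds for the weights.} Decompose each link as $\sum_{x,y}\theta_x\mathcal C\theta_y$ and use Lemma~\ref{cov}. Suppose that $j_x$ link ends lie at $x$. Cauchy's estimate, with radius $\eta/j_x$ in each of these directions, reduces the derivatives to Lemma~\ref{point} at the cost $\prod_x(j_x/\eta)^{j_x}$.

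The other ends of these $j_x$ links lie at distinct points of $\Gamma$, since they belong to distinct atoms. For large $r$, volume comparison shows that a ball of radius $t$ contains at most $Ke^{\mu t/4}$ points of $\Gamma$. Hence $j_x^{j_x}$ is at most the product of $Ke^{\mu\cdot\text{length}/4}$ over these links. By Lemmas~\ref{gauss} and~\ref{point},
\begin{equation}\label{zbound}
|\mathfrak z(\mathcal P)|\le\sum_{\text{trees}}\prod_{\A\A'}\Big(\sum_{x\in X_\A,\,y\in X_{\A'}}Ke^{-\mu\dist(x,y)/2}\Big)\prod_\A\Lambda^{-1/3}(Ce^{-L_0})^{|X_\A|}e^{-\mathcal E_\A/2}.
\end{equation}

Summing over the increments costs at most $Ke^{-c\Lambda}\le1$ for each bad point. There are at most $C^j$ connected sets of $j$ points containing a given point. We now fix $L_0$, and hence $L$, to dominate these absolute constants.

We sum over the trees starting from the leaves, as in \cite{Br86}. Each link contributes at most $K$ times the size of the atom to which it is attached, and each new atom contributes $O(\Lambda^{-1/3})$. Thus, for some $\mu'=\mu'(K)>0$ and all $\Lambda\ge\Lambda_0(K)$,
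\begin{equation}\label{KP}
\sup_x\sum_{\mathcal P\ni x}|\mathfrak z(\mathcal P)|\,e^{3|\mathcal P|+\mu'\operatorname{diam}\mathcal P}\le K\Lambda^{-1/3},
\end{equation}
where $|\mathcal P|=\sum|X_\A|$.

\emph{Derivatives.} In a smooth family, a parameter enters $\mathfrak z(\mathcal P)$ in three ways.
\begin{itemize}
\item It enters $W_x$ and $W_Y$, which are linear in $\nu$ and $b'$. These derivatives are bounded by Cauchy's estimate and the last assertion of Lemma~\ref{point}.
\item It enters the factor containing $A$ and the phases of small atoms. These are present only if there are bad points. Their derivatives produce polynomials in $\Lambda$, $|X|$, $|h|_x$ and $\|\xi\|_x$. They are absorbed by the spare factors $e^{-\mathcal E_\A/4}$ and $e^{-c_2\|\xi\|_x^2/2}$, up to a power of $|X|$.
\item It enters the covariance. The derivative of a link obeys the same bound as the link, by Lemma~\ref{cov}. The derivative of $\E_s$ inserts two further field derivatives contracted with $\dot{\mathcal C}$, which we estimate as before.
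\end{itemize}
A fixed number of derivatives therefore costs only a power of $|\mathcal P|$. So \eqref{KP}, with $2|\mathcal P|$ in place of $3|\mathcal P|$, holds for the derivatives of $\mathfrak z$. This applies to polymers made of small atoms, and to all polymers if $b$ is fixed. If the derivative is concentrated at $y$, each term has in addition a factor that decays exponentially in $\dist(y,\mathcal P)$.

\emph{Conclusion.} We use the Koteck\'y--Preiss theorem \cite{KP86}. When the left side of \eqref{KP}, with $2|\mathcal P|$ in the exponent, is below a small absolute constant, the logarithm of the polymer partition function is an absolutely convergent sum over clusters of polymers. The clusters containing a given point and having diameter at least $t$ contribute $O(e^{-c_Kt})$. These sums are holomorphic in the weights and vanish when the weights do. So they, and their derivatives in the parameters, carry a factor $O(\Lambda^{-1/3})$.

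Define $\Psi$ as the sum over the clusters all of whose atoms are small. This makes sense without the integrality of $\Lambda b(M)$, and does not depend on $\vartheta$. Property (a) follows. The omitted clusters have diameter at least $r/2$, which gives (b) by \eqref{atoms}.

For (c), the clusters that are not contained in $B(y,r'/4)$ contribute $O(\Lambda^{-1/3}e^{-c_Kr'})$ to either derivative. The remaining clusters are the same in both frames. Their weights are given by the same formula in terms of the local data and the covariance, and these differ by exponentially small amounts, by hypothesis and by Lemma~\ref{cov}.

We interpolate linearly, first in the local data and then in the covariance. The first step is covered by the last assertion of Lemma~\ref{point}. For the second, the functions $\mathcal G_\A$ of the two systems differ by an exponentially small multiple of $\sum\|\xi\|_x^2$. Hence \eqref{sup} holds for one choice of $\mathcal G_\A$ with respect to both covariances, and Lemma~\ref{gauss} extends to their convex combinations. The bounds for second derivatives now give (c). \qed

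\section{Proof of main results}\label{S4}

\subsection{Expansion of local quantities}

Fix $y\in M$ and an orthonormal basis at $y$. Let $g^y$ and $\rho^y$ be the metric $g$ and the density $\rho$ in the corresponding normal coordinates. Let $\varsigma$ be a cutoff with values in $[0,1]$, equal to one on $[0,1]$ and to zero on $[2,\infty)$.

For a large integer $r$ and $|\varepsilon|\le r^{-2}$, the \emph{model} $T(r,\varepsilon)$ is the torus $(\R/10r\Z)^d$ with metric and density
\[
\delta_{ij}+\varsigma(|x|/r)\big(g^y_{ij}(\varepsilon\ell x)-\delta_{ij}\big),\qquad\rho(y)+\varsigma(|x|/r)\big(\rho^y(\varepsilon\ell x)-\rho(y)\big).
\]
If $y=y_l$, we may also place the charge $q_l$ at the origin. We give the model the flat frame with $\Gamma=\Z^d$. By Lemma~\ref{adm}, the formulas \eqref{data} define admissible data on it, and they form a smooth family in the variable $r\varepsilon$.

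On $M$ we take $\varepsilon=n^{-1/d}$ and $r=\lfloor\varepsilon^{-1/2}\rfloor$. The ball $B(y,r)$ is then isometric to the corresponding ball of the model. We can choose a frame on $M$ that coincides with the frame of the model on this ball. To do so, flatten the reference metric in $B(y,2r)$ and extend the net. We call such a frame \emph{adapted to $y$}.

\begin{lem}\label{taylor}
Let $F$ be a quantity attached to $y\in M$, and let $F(r,\varepsilon)$ be a quantity attached to the model and depending smoothly on its metric and density. Suppose that
\begin{itemize}
\item[(i)] $|\partial_\varepsilon^jF(r,\varepsilon)|\le C_jr^{j+C}$ for all $j$;
\item[(ii)] $F(r,\varepsilon)-F(r',\varepsilon)=O(e^{-cr})$ for $r\le r'\le2r$ and $|\varepsilon|\le(2r)^{-2}$;
\item[(iii)] $F=F(r,n^{-1/d})+O(e^{-cr})$ for the above value of $r$ and for every orthonormal basis.
\end{itemize}
Suppose also that these bounds are uniform for bounded families of metrics and densities, and that (i) persists under differentiation in their Taylor coefficients. Then $F\sim\sum_{j\ge0}n^{-2j/d}F_j(y)$, where $F_j$ is a local invariant of weight $2j$.
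\end{lem}

\begin{proof}
Replacing $g^y$ and $\rho^y$ by their Taylor polynomials of degree $j$ does not change $\partial_\varepsilon^jF(r,0)$. After this replacement, $F(r,\varepsilon)$ is a smooth function of the products $\varepsilon^{|\alpha|}\partial^\alpha g^y(0)$ and $\varepsilon^{|\alpha|}\partial^\alpha\rho^y(0)$. So $\partial^j_\varepsilon F(r,0)$ is a polynomial of weight $j$ in the Taylor coefficients.

The difference in (ii) is exponentially small on an interval of length of order $r^{-2}$, and all its derivatives are polynomially bounded. By the Landau--Kolmogorov interpolation inequality, its derivatives at zero are $O(r^{-\infty})$. Hence these polynomials converge as $r\to\infty$, faster than any power of $r$. The same argument applies to their derivatives in $\rho(y)$.

By (i), Taylor's formula of order $j$ has remainder $O(r^{C}(r\varepsilon)^{j+1})$, and $r\varepsilon\le\varepsilon^{1/2}$. With (iii), this gives a complete expansion of $F$ in powers of $\varepsilon$. Averaging over orthonormal bases makes the coefficients $O(d)$-invariant and removes those of odd weight.
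\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Let $\mathcal N_0$ be the integral $\mathcal N$ with $H$ replaced by $H_0(\varphi)=\|\varphi\|_{L^2}^2$. By Lemma~\ref{SG},
\begin{equation}\label{split}
\log\frac{Z_N}{N!}=\log\frac{\mathcal N_0}{2\pi}+\Big(\mathcal R+\log\frac{\mathcal N}{\mathcal N_0}+\log|\Xi|\Big).
\end{equation}

\emph{The Gaussian term.} Let $\lambda_j$ be the nonzero eigenvalues of $\Delta_g$. Then
\[
\log\frac{\mathcal N_0}{2\pi}=-\frac12\log(2\pi n)-\frac12\sum_j\phi(\varepsilon^2\lambda_j),\qquad\phi(\lambda)=\log\Big(1+\frac\gamma{\lambda(1+S^2\lambda)^p}\Big).
\]
Let $\tilde\phi$ be the Mellin transform of $\phi$. The sum equals
\[
\frac1{2\pi i}\int\tilde\phi(s)\zeta(s)\varepsilon^{-2s}\,ds,
\]
taken over a vertical line with $d/2<\re s<m$.

The function $\tilde\phi$ has the principal part $s^{-2}+s^{-1}\log\gamma$ at zero, and simple poles at the negative integers. It decays exponentially in vertical strips, because $\phi$ is holomorphic in a sector. The function $\zeta$ grows at most polynomially there \cite{DG75}. We may thus move the line to the left.

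The residue at zero is
\[
\zeta'(0)+(\mathfrak a-1)\Big(\log\gamma+\frac2d\log n\Big).
\]
The other poles are simple. Their residues are heat coefficients, that is, integrals of local invariants of weight $2j$, multiplied by $n^{1-2j/d}$. The term $\mathfrak a\log\gamma$ is also of this form. Up to such terms,
\[
\log\frac{\mathcal N_0}{2\pi}=\Big(\frac{1-\mathfrak a}d-\frac12\Big)\log n+\frac12\log\frac{\gamma\,{\det}'\Delta_g}{2\pi}.
\]
It remains to show that the bracket in \eqref{split} produces only local terms.

\emph{A density for $\log|\Xi|$.} Let $\nu^{\rm s}$ be the symmetrisation of $\nu$ under $\omega\mapsto-\omega$. For $t\ge1$, consider the data
\[
\Lambda_t=t\Lambda,\qquad A_t=A,\qquad\nu_t=t^{-1}\nu+(1-t^{-1})\nu^{\rm s},\qquad b_t=t^{-1}b .
\]
This deformation multiplies the real part of the action by $t$ and leaves its imaginary part unchanged. The quantities $f$, $H$, $\Lambda_tb_t$ and $\Lambda_tb_t'$ do not depend on $t$. Hence the data are admissible with the same $K$, and $\Lambda_tb_t(M)=N$. By Proposition~\ref{key}(a) and (b), $\log|\Xi_t|\to0$ as $t\to\infty$.

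Since $\Xi$ depends only on $\Lambda A$, $\Lambda\nu$ and $\Lambda b$, the derivative $t\partial_t\log|\Xi_t|$ is the derivative in the direction $(\dot A,\dot\nu)=(A,\nu^{\rm s})$ at fixed $\Lambda_t$ and $b_t$. We now localise this direction.

Let $\varpi(y,u)$ be a fixed bump function of the distance in the true metric, normalised so that $\int\varpi(y,u)\,dy=1$. Write
\[
A(\varphi)=\sum_jc_j\int|\mathsf D^j\varphi|^2,
\]
where $\mathsf D^j=\Delta^{j/2}$ for even $j$ and $\mathsf D^j=\nabla\Delta^{(j-1)/2}$ for odd $j$. Put
\[
A^y(\varphi)=\sum_jc_j\int\varpi(y,\cdot)|\mathsf D^j\varphi|^2,\qquad\nu^y(d\omega)=\frac1{|\omega|}\sum_i\varpi(y,u_i)\,\nu^{\rm s}(d\omega).
\]
Let $F_t(y)$ be the derivative of $\log|\Xi_t|$ in the direction $(A^y,\nu^y)$. This direction is concentrated at $y$, and its integral over $y$ is $(A,\nu^{\rm s})$. Therefore
\begin{equation}\label{density}
\log|\Xi|=\int_MF_\Xi(y)\,dy,\qquad F_\Xi(y)=-\int_1^\infty F_t(y)\,\frac{dt}t .
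\end{equation}
The definition of $F_t(y)$ involves no frame. By Proposition~\ref{key}(b), we may compute it as $\re\dot\Psi$ in any frame we like, with an error $O(t^{-1/3}e^{-cr})$. All bounds in that proposition carry the factor $t^{-1/3}$, so they may be integrated in \eqref{density}.

We also need the density $F_\Xi^0(y)$ of the data obtained by deleting the point charges while keeping $n$. The total charge may then fail to be an integer, so we define $F^0_\Xi$ by the same formula with $\re\dot\Psi$, using a frame adapted to $y$.

Up to $O(e^{-cr})$, the choice of frame is again immaterial. To see this, add to $\Lambda b$ a point mass of size less than one, at distance $2r$ from $y$, which makes the total an integer. By Proposition~\ref{key}(c), this changes $\dot\Psi$ by an exponentially small amount in any frame. After the change, (b) applies.

\emph{The other densities.} We have
\[
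\log\frac{\mathcal N}{\mathcal N_0}=-\frac12\int_0^1\tr\Big((H-H_0)\big(A+H_0+s(H-H_0)\big)^{-1}\Big)\,ds .
\]
Inserting $\varpi(y,\cdot)$ in the trace gives a density. Lemma~\ref{cov}, whose proof applies to these resolvents, shows that this density is smooth in the data and depends exponentially weakly on distant data.

In the same way, $\mathcal R$ is the integral of a density, plus the terms
\begin{equation}\label{guest}
q_l(w\rho)(y_l)-\tfrac12q_l^2w(y_l,y_l)+q_lv(y_l),
\end{equation}
plus exponentially small interactions between the points $y_l$. Smoothness and locality of these quantities follow from \eqref{wbound}, the statements after it, and \eqref{tree}.

\emph{Conclusion.} Let $F(y)$ be the sum of the three densities, and $F^0(y)$ the same sum without point charges. By locality,
\[
\int_MF\,dy=\int_MF^0\,dy+\sum_l\int_{B(y_l,r/8)}(F-F^0)\,dy+O(e^{-cr}).
\]

We apply Lemma~\ref{taylor} to $F^0(y)$, using the same density at the origin of the model. For the part coming from $\Xi$, condition (i) is Proposition~\ref{key}(a). Conditions (ii) and (iii) follow from Proposition~\ref{key}(c), because the data agree on a ball of radius $r/2$ up to $O(e^{-cr})$. Since $M$ has volume $n/\Lambda$ in the unit $\ell$, integration over $y$ gives the terms $n^{1-2j/d}\int\mathfrak f_j$.

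Next we apply the lemma to the integral over $B(y_l,r/8)$, and to \eqref{guest}, using the model centred at $y_l$ with and without its point charge. For (iii) we compute both $F$ and $F^0$ throughout this ball in the frame adapted to $y_l$, which is allowed by the frame independence shown above. For (ii) we use that $F-F^0$ decays exponentially away from $y_l$. This gives the terms $n^{-2j/d}\mathfrak g_j(q_l;y_l)$.

All bounds are uniform for $\rho$ in bounded subsets of $C^\infty(M)$. Theorem~\ref{main} follows from \eqref{split}. \qed

\subsection{Proof of the corollaries}

The local invariants of weight two are spanned by $\mathrm{Scal}_g$, $|\nabla\rho|^2$ and $\Delta_g\rho$, with coefficients depending on $\rho$. The last can be removed by integrating by parts. Corollary~\ref{cor3} is thus the case $d=3$, $J=1$ of the theorem.

\begin{proof}[Proof of Corollary~\ref{cor2}]
Let $\tau_V=\gamma^{-1}\Delta(1+R^2\Delta)^pV$, where $\Delta=\Delta_g/n$. Completing the square as in Lemma~\ref{SG}, we find that $Z_N[V]$ is the partition function \eqref{ZN} with $\rho=1-\tau_V$, multiplied by
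\[
\exp\Big(-n\int_MV+\sum_lq_lV(y_l)+\frac1{2\gamma}\int_M|\nabla V|^2+O(n^{-1})\Big).
\]
The function $\tau_V$ has mean zero and is $O(n^{-1})$ in $C^\infty$. Hence $n\int\mathfrak f_0=nf+O(n^{-1})$. By the Gauss--Bonnet theorem, $\int\mathfrak f_1=c_0\chi+O(n^{-1})$. It remains to put $\mathfrak a=\chi/6$ and $\gamma=2\pi\beta$ in Theorem~\ref{main}. The error is uniform for $V$ in bounded subsets of $C^\infty(M)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corS}]
The function $V$ is smooth on the sphere, and $\int V\,d\mu=(1-\frac\beta4)(E+4I)$. We have $dx=n\varrho\,dA$, and
\begin{align*}
2\pi G_0(z,w)&=-\log|z-w|-U(z)-U(w)-I,\\
2\pi G_0(z,z)&=\tfrac12\log(n\varrho(z))-2U(z)-I+\text{const}.
\end{align*}
For $R=0$, substitution gives
\begin{align*}
Z_N[V]&=\mathcal Z_N\,n^{(1-\beta/4)N}\exp\Big(\frac\beta2In^2+\beta n\sum_lq_lU(y_l)+\text{const}\cdot\Big(N+\sum_lq_l^2\Big)\Big)\\
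&\quad\times\prod_l(n\varrho(y_l))^{-\beta q_l^2/4}\prod_{l<l'}|y_l-y_{l'}|^{\beta q_lq_{l'}},
\end{align*}
and Corollary~\ref{cor2} applies.

For $R>0$, identity \eqref{Y} produces in addition the factor $e^{2\pi\beta\Sigma_R}$, the exponential of a constant multiple of $n$, and the self-energies $Y_R(x,x)$. By the heat kernel expansion,
\[
Y_R(x,x)=\text{const}+\text{const}\cdot\mathrm{Scal}_g(x)/n+O(n^{-2})
\]
in $C^\infty$. We absorb the nonconstant part into $V$. By the Gauss--Bonnet theorem, these terms change only $\tilde f$, $\tilde c_0$ and $\tilde c$.
\end{proof}

\begin{thebibliography}{BHWY26}
\bibitem[AR95]{AR95} A. Abdesselam and V. Rivasseau, \emph{Trees, forests and jungles: a botanical garden for cluster expansions}, in Constructive Physics, Lecture Notes in Phys. \textbf{446}, Springer, 1995, 7--36.
\bibitem[AS21]{AS21} S. Armstrong and S. Serfaty, \emph{Local laws and rigidity for Coulomb gases at any temperature}, Ann. Probab. \textbf{49} (2021), 46--121.
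\bibitem[BGV]{BGV} N. Berline, E. Getzler and M. Vergne, \emph{Heat Kernels and Dirac Operators}, Springer, 1992.
\bibitem[Bo25]{Bo25} L. Bourgoin, \emph{Free energy of the Coulomb gas in the determinantal case on Riemann surfaces}, arXiv:2508.20598.
\bibitem[BL26]{BL26} J. Boursier and T. Lebl\'e, \emph{Existence of a fluid phase for the two-dimensional one-component plasma}, arXiv:2611.17174.
\bibitem[Br86]{Br86} D. C. Brydges, \emph{A short course on cluster expansions}, in Critical Phenomena, Random Systems, Gauge Theories (Les Houches, 1984), North-Holland, 1986, 129--183.
\bibitem[BF80]{BF80} D. C. Brydges and P. Federbush, \emph{Debye screening}, Comm. Math. Phys. \textbf{73} (1980), 197--246.
\bibitem[BK87]{BK87} D. C. Brydges and T. Kennedy, \emph{Mayer expansions and the Hamilton--Jacobi equation}, J. Stat. Phys. \textbf{48} (1987), 19--49.
\bibitem[BHWY26]{BHWY26} S.-S. Byun, H. Hedenmalm, A. Wennman and E. Yoo, \emph{Free energy expansion for determinantal Coulomb gases with general external potentials}, arXiv:2612.34400.
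\bibitem[BKSY25]{BKSY25} S.-S. Byun, N.-G. Kang, S.-M. Seo and M. Yang, \emph{Free energy of spherical Coulomb gases with point charges}, arXiv preprint, January 2025.
\bibitem[CLW15]{CLW15} T. Can, M. Laskin and P. Wiegmann, \emph{Geometry of quantum Hall states: gravitational anomaly and transport coefficients}, Ann. Physics \textbf{362} (2015), 752--794.
\bibitem[DG75]{DG75} J. J. Duistermaat and V. W. Guillemin, \emph{The spectrum of positive elliptic operators and periodic bicharacteristics}, Invent. Math. \textbf{29} (1975), 39--79.
\bibitem[FK14]{FK14} F. Ferrari and S. Klevtsov, \emph{FQHE on curved backgrounds, free fields and large $N$}, J. High Energy Phys. \textbf{2014} (2014), 086.
\bibitem[Fo91]{Fo91} P. J. Forrester, \emph{Finite-size corrections to the free energy of Coulomb systems with a periodic boundary condition}, J. Stat. Phys. \textbf{63} (1991), 491--504.
\bibitem[Im83]{Im83} J. Z. Imbrie, \emph{Debye screening for jellium and other Coulomb systems}, Comm. Math. Phys. \textbf{87} (1983), 515--565.
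\bibitem[JMP94]{JMP94} B. Jancovici, G. Manificat and C. Pisani, \emph{Coulomb systems seen as critical systems: finite-size effects in two dimensions}, J. Stat. Phys. \textbf{76} (1994), 307--329.
\bibitem[JT96]{JT96} B. Jancovici and G. T\'ellez, \emph{Coulomb systems seen as critical systems: ideal conductor boundaries}, J. Stat. Phys. \textbf{82} (1996), 609--632.
\bibitem[KMMW17]{KMMW17} S. Klevtsov, X. Ma, G. Marinescu and P. Wiegmann, \emph{Quantum Hall effect and Quillen metric}, Comm. Math. Phys. \textbf{349} (2017), 819--855.
\bibitem[KP86]{KP86} R. Koteck\'y and D. Preiss, \emph{Cluster expansion for abstract polymer models}, Comm. Math. Phys. \textbf{103} (1986), 491--498.
\bibitem[LS17]{LS17} T. Lebl\'e and S. Serfaty, \emph{Large deviation principle for empirical fields of log and Riesz gases}, Invent. Math. \textbf{210} (2017), 645--757.
\bibitem[LY86]{LY86} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. \textbf{156} (1986), 153--201.
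\bibitem[Se23]{Se23} S. Serfaty, \emph{Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{59} (2023), 1074--1142.
\bibitem[SY25]{SY25} S. Shen and J. Yu, \emph{Geometric Zabrodin--Wiegmann conjecture for integer quantum Hall states}, Comm. Math. Phys. (2025).
\bibitem[St93]{St93} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.
\bibitem[Te05]{Te05} G. T\'ellez, \emph{Debye--H\"uckel theory for two-dimensional Coulomb systems living on a finite surface without boundaries}, arXiv:cond-mat/0409093.
\bibitem[TT05]{TT05} A. Torres and G. T\'ellez, \emph{General considerations on the finite-size corrections for Coulomb systems in the Debye--H\"uckel regime}, arXiv:cond-mat/0404588.
\bibitem[ZW06]{ZW06} A. Zabrodin and P. Wiegmann, \emph{Large-$N$ expansion for the 2D Dyson gas}, J. Phys. A \textbf{39} (2006), 8933--8964.
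\end{thebibliography}
\end{document}
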